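# Sharp rates for maps and flows in the multidimensional weak invariance principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how fast the Birkhoff sums and integrals of an $\mathbb R^N$-valued Hölder observable approach Brownian motion, for maps and flows modelled by Young towers. With exponential tails and a nonzero limit, the rate is exactly $n^{-1/2}\log n$ in the Prokhorov metric and in every Wasserstein metric. The almost sure invariance principle then holds with error $O(\log n)$, as conjectured by Cuny, Dedecker, Korepanov and Merlevède. With tails $O(t^{-p})$, $p>2$, the rates are $n^{-(p-2)/(2p)}$ in $q$-Wasserstein for $q<p$ and $n^{-(p-2)/(2(p+1))}$ in Prokhorov. Intermittent maps attain both.

## 1 Introduction

For many chaotic systems, the rescaled Birkhoff sums of a regular observable converge in law to a Brownian motion. This is the weak invariance principle (WIP). We study its speed for systems modelled by Young towers [Y1, Y2], where the answer depends on the tails of a return time $\tau$.

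For real observables and $\tau\in L^p$, Antoniou and Melbourne [AM] obtained the Prokhorov rate $n^{-(p-2)/(4p)}$. Wasserstein rates followed in [LiuW, DMR]. Paviato [P] treated vector-valued observables and flows. He proved the $1$-Wasserstein rate $n^{-(p-2)/(2p)}(\log n)^{(p-1)/(2p)}$ for $p\in(2,3)$, which gives $n^{-1/6+\epsilon}$ for all larger $p$. For real observables and bounded $\tau$, he also proved the Prokhorov rate $n^{-1/4}(\log n)^{3/4}$. Fleming-Vázquez [F] reached $n^{-1/4+\epsilon}$ in any dimension for maps with superpolynomial tails. Melbourne and Wang [MW] reached $n^{-1/4}(\log n)^{1/2}$ for real observables of flows with $p\ge4$.

Smaller errors are known in the almost sure invariance principle (ASIP), through the method of Berkes, Liu and Wu [BLW]. For real observables of maps, the error is $o(n^{1/p})$ when $\tau\in L^p$, and $O((\log n)^2)$ when the tails are exponential [K, C1, C2, C3]. It is conjectured in [C2, Section 1] that the latter can be lowered to $O(\log n)$, the error of Komlós, Major and Tusnády [KMT] for independent summands. The closest work to ours is that of Li and Wu [LiW], which applies in any dimension. For maps with exponential tails they obtain the almost sure error $o(n^\epsilon)$ and the Wasserstein rate $n^{-1/2+\epsilon}$. For $\tau\in L^p$ they obtain the almost sure error $o(n^{1/p})$, for maps and suspension flows.

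We prove upper bounds with no logarithmic or $n^\epsilon$ loss, together with matching lower bounds. For exponential tails the rate is $n^{-1/2}\log n$, and the conjecture of [C2] holds in every dimension, for flows as well as maps. For polynomial tails we find the sharp rate in the Prokhorov metric and in the $q$-Wasserstein metric for every $q\ge1$. The covariance may be singular, and the exponential contraction along stable leaves assumed in [P, MW] is not needed.

As an example, take the LSV map [LSV] with parameter $\alpha\in(0,\frac12)$,
$$Tx=\begin{cases}x(1+2^\alpha x^\alpha),&x\in[0,1/2),\\ 2x-1,&x\in[1/2,1].\end{cases}$$
For a mean zero Hölder observable $v\colon[0,1]\to\mathbb R^N$ with $v(0)\ne0$, the distance to Brownian motion has exact order $n^{-(1-2\alpha)/2}$ in $q$-Wasserstein for $q<1/\alpha$. In Prokhorov it has exact order $n^{-(1-2\alpha)/(2(1+\alpha))}$.

The proof has two main steps. First, we add one Gaussian vector to the Birkhoff sum and carry it from block to block. This converts the block sums into independent vectors with a smooth law, at a cost that does not accumulate. Second, we transport these vectors to Gaussian ones along a velocity field that we rewrite in the Haar basis, so that each dyadic scale contributes an error of order one.

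Several ingredients are borrowed. The dyadic decomposition goes back to [KMT], and its use for smooth, almost Gaussian vectors to [GZ]. Stein kernels were applied to strong approximation by Chatterjee [Ch], and to Wasserstein bounds along a Gaussian interpolation in [LNP]. We use the Nagaev–Guivarc'h perturbation method [HH] and the Sinai–Bowen reduction to one-sided observables [Bo]. The passage to real time by first passage times is the device of [LiW, Theorem 2.15]; see [MR] for an earlier argument for Markov chains.

Section 2 states the results. Section 3 contains the transport argument, and Section 4 the approximation for a Gibbs–Markov shift. Section 5 proves the upper bounds for maps and flows, and Section 6 proves the lower bounds.

**Notation.** The positive constants $c,C$ may change from line to line. We write $a\ll b$ for $a\le Cb$, and $a\asymp b$ for $a\ll b\ll a$. The product $z\cdot z'=\sum_i z_iz_i'$ is bilinear on $\mathbb C^d$, and $A:A'=\sum_{i,j}A_{ij}A'_{ij}$. Two couplings with a common marginal are always glued by making them conditionally independent given that marginal.

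## 2 Setup and main results

### 2.1 Metrics for probability measures

For random elements $\xi,\xi'$ of $C([0,1],\mathbb R^N)$ and $q\in[1,\infty)$, let
$$\mathcal W_q(\xi,\xi')=\inf\big(\mathbb E|\xi-\xi'|_\infty^q\big)^{1/q},$$
with the infimum over all couplings. By Strassen's theorem, the Prokhorov distance $\Pi(\xi,\xi')$ is the infimum of those $\epsilon>0$ for which some coupling has $\mathbb P(|\xi-\xi'|_\infty>\epsilon)\le\epsilon$.

### 2.2 Nonuniformly hyperbolic maps and flows

Let $(X,\operatorname{dist})$ be a bounded metric space and let $T\colon X\to X$ be measurable. Let $Y\subset X$ have an at most countable measurable partition $\{Y_a\}_{a\in\mathcal A}$. Let $\tau\colon Y\to\mathbb Z^+$ take a constant value $\tau(a)$ on each $Y_a$. Suppose that $F=T^\tau$ maps $Y$ into itself and preserves a probability measure $\mu$, with $\tau\in L^2(\mu)$.

The itinerary $\omega(y)=(a_0,a_1,\dots)\in\Omega=\mathcal A^{\mathbb N_0}$ is defined by $F^ky\in Y_{a_k}$. Write $\bar\mu$ for its law and $\sigma$ for the shift. Let $s(\omega,\omega')$ be the first index at which two sequences differ, and put $s(y,y')=s(\omega(y),\omega(y'))$. We assume the following, for some $\theta\in(0,1)$.

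**(H1)** The transfer operator of $\sigma$ with respect to $\bar\mu$ is $Pu(\omega)=\sum_a\zeta(a\omega)u(a\omega)$, where $\zeta>0$, $P1=1$ and
$$|\log\zeta(a\omega)-\log\zeta(a\omega')|\le C\theta^{s(\omega,\omega')}.$$

**(H2)** For $0\le k<s(y,y')$ and $0\le j<\tau(F^ky)$,
$$\operatorname{dist}(T^jF^ky,T^jF^ky')\le C(\theta^k+\theta^{s(y,y')-k}).$$

These conditions hold for the expanding and hyperbolic systems of [P, Sections 2 and 6]. Since (H2) asks for contraction only at returns to $Y$, it also allows the intermittent baker's maps discussed in [F].

In continuous time, let $\Psi_t$ be a flow or semiflow on a bounded metric space $M\supset X$. Assume that $\operatorname{dist}(\Psi_tx,\Psi_tx')\le C\operatorname{dist}(x,x')$ for $t\in[0,1]$. Suppose that $Tx=\Psi_{r(x)}x$ is a map as above. The roof $r\colon X\to[1,\infty)$ is assumed bounded, and Hölder on the sets $T^jY_a$, $0\le j<\tau(a)$, with a common exponent and constant.

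We treat both cases together by setting $r\equiv1$ and $\Psi_t=T^{\lfloor t\rfloor}$ for maps. Let $\varphi=\sum_{j<\tau}r\circ T^j$ and $\bar\varphi=\int\varphi\,d\mu$. Choose $y$ with law $\bar\varphi^{-1}\varphi\,d\mu$, and then choose $u$ uniformly in $[0,\varphi(y))$, with $u$ an integer in the case of maps. The law of $\Psi_uy$ is the usual invariant measure on $X$ or $M$.

Fix $N\ge1$ and an $\mathbb R^N$-valued Hölder observable $v$ with mean zero for this measure. Define
$$S(t)=\int_0^tv(\Psi_{u+s}y)\,ds,\qquad W_n(t)=n^{-1/2}S(nt).$$
For maps, $W_n$ is the linearly interpolated Birkhoff sum. We write $W$ for the limiting Brownian motion in the WIP and $\Sigma$ for its covariance, which is identified in Section 5.2.

### 2.3 Rates in the WIP for maps and flows

**Theorem 2.1.** *Suppose that $\mu(\tau>t)\ll e^{-ct^\gamma}$ for some $\gamma\in(0,1]$. For every $q\in[1,\infty)$ there is $C>0$ such that, for all $n\ge2$,*
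$$\mathcal W_q(W_n,W)+\Pi(W_n,W)\le Cn^{-1/2}(\log n)^{1/\gamma}.$$

**Theorem 2.2.** *Suppose that $\mu(\tau>t)\ll t^{-p}$ for some $p>2$. For every $q\in[1,\infty)$ there is $C>0$ such that, for all $n\ge2$,*
$$\Pi(W_n,W)\le Cn^{-\frac{p-2}{2(p+1)}},\qquad
\mathcal W_q(W_n,W)\le C\begin{cases}n^{-\frac{p-2}{2p}},&q<p,\\ n^{-\frac{p-2}{2p}}(\log n)^{1/p},&q=p,\\ n^{\frac12-\frac{p-1}q},&q>p.\end{cases}$$
*If $\tau\in L^p$, the logarithm can be omitted.*

**Theorem 2.3.** *Under the hypothesis of Theorem 2.1, the process $S$ can be coupled with a Brownian motion $W$ on $[0,\infty)$, of covariance $\Sigma$, so that*
$$S(t)-W(t)=O\big((\log t)^{1/\gamma}\big)\quad\text{almost surely as }t\to\infty.$$

The case $\gamma=1$ covers Axiom A maps and flows and dispersing billiard maps. For $\gamma<1$, Theorem 2.3 improves the error $(\log n)^{1+1/\gamma}$ of [C2].

To state the lower bounds, define the induced observable $V(y)=\int_0^{\varphi(y)}v(\Psi_sy)\,ds$.

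**Theorem 2.4.** *The following hold for all large $n$.*

*(a) If $\Sigma\ne0$, then $\mathcal W_1(W_n,W)$ and $\Pi(W_n,W)$ are at least $cn^{-1/2}\log n$. Moreover, no coupling satisfies $S(t)-W(t)=o(\log t)$ almost surely.*

*(b) Suppose that $|V|\ge c_0\tau$ wherever $\tau$ is large enough, for some $c_0>0$. If $\mu(\tau>t)\asymp t^{-p}$ with $p>2$, then each displayed bound in Theorem 2.2 is the exact order. If $-\log\mu(\tau>t)\asymp t^\gamma$ as $t\to\infty$, with $\gamma\in(0,1)$, then the bound in Theorem 2.1 is the exact order of both distances.*

For the LSV map, take the first return to $Y=[1/2,1]$, so that $\mu(\tau>t)\asymp t^{-1/\alpha}$. An excursion spends a bounded number of steps outside any given neighbourhood of $0$. Hence $V=\tau v(0)+o(\tau)$, and part (b) gives the rates stated in the introduction.

## 3 Coupling almost Gaussian vectors

There is no dynamics in this section. Its notation is local, and its constants depend only on the dimension $d$.

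### 3.1 Construction of a smooth law

Let $Q$ be holomorphic on $\{z\in\mathbb C^d:|z|<R\}$ and real on real arguments, with
$$|Q(z)-\tfrac12z\cdot z|\le|z|^3/R.\tag{3.1}$$
The function $e^{Q(i\xi)}$ need not be a characteristic function. We show that it is very close to one, whose law has an approximate Stein kernel.

**Lemma 3.1.** *There is $\delta\in(0,1)$ such that the following holds for large $R$. There exist a random vector $U$ with $|U|\le R$ and density at most $Ce^{-|x|^2/3}$, a function $A$ with values in real symmetric matrices, and an $\mathbb R^d$-valued function $b$, such that:*

*(a) $|\mathbb Ee^{i\xi\cdot U}-e^{Q(i\xi)}|\le Ce^{-cR^2}$ for $|\xi|\le\delta R$;*

*(b) for every smooth $G$,*
$$\mathbb E[U\cdot\nabla G(U)]=\mathbb E\big[(I+A(U)):\nabla^2G(U)+b(U)\cdot\nabla G(U)\big];$$

*(c) $|A(U)|\le C(1+|U|)/R$ and $|\mathbb EA(U)|+\mathbb E|b(U)|^2\le Ce^{-cR^2}$.*

*Proof.* By Cauchy's estimates, $\|\nabla^2Q(z)-I\|\le C|z|/R$ and $|\nabla^3Q|\le C/R$ for $|z|\le R/2$. Choose $\delta$ so that $3\sqrt d\,\delta\le\frac14$ and $\|\nabla^2Q-I\|\le\frac12$ on the ball $|z|\le3\sqrt d\,\delta R$. For real $a,\xi$ with $a+i\xi$ in this ball, Taylor's formula gives
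$$\tfrac14|a|^2\le Q(a)\le\tfrac34|a|^2,\qquad \operatorname{Re}Q(a+i\xi)\le Q(a)-\tfrac14|\xi|^2.\tag{3.2}$$

Let $\mathcal C=[-\delta R,\delta R]^d$ and $R_1=\delta R/4$. Take an even smooth cutoff $\psi$, equal to $1$ on $\mathcal C$ and supported in $2\mathcal C$, with derivatives bounded uniformly in $R$. For $\Phi$ holomorphic on $|z|<R/2$ and real on real arguments, define the real Schwartz function
$$[\Phi](x)=(2\pi)^{-d}\int\psi(\xi)\Phi(i\xi)e^{Q(i\xi)-i\xi\cdot x}\,d\xi.$$
Its integral is $\Phi(0)$.

Suppose that $|\Phi(z)|\le1+|z|$. If $a$ is real with $|a|\le R_1$ and $a\cdot x\ge0$, then
$$[\Phi](x)=(2\pi)^{-d}\int_{\mathcal C}\Phi(a+i\xi)e^{Q(a+i\xi)-(a+i\xi)\cdot x}\,d\xi+O(e^{-2R_1^2}).\tag{3.3}$$
For $a=0$ this follows from (3.2). In general, replace $a$ by $ta$ in the integral and differentiate in $t\in[0,1]$. The divergence theorem leaves an integral over $\partial\mathcal C$, where the exponential has modulus at most $e^{R_1^2-\delta^2R^2/4}=e^{-3R_1^2}$. This proves (3.3).

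Let $|x|\le R_1/2$. The contraction principle gives a real $a$ with $\nabla Q(a)=x$ and $|a|\le2|x|$. By convexity and (3.2), we have $a\cdot x\ge0$, and $J(x)=a\cdot x-Q(a)$ lies between $|x|^2/3$ and $|x|^2$. The exponent in (3.3) equals
$$-J(x)-\tfrac12\xi\cdot\nabla^2Q(a)\xi+O(|\xi|^3/R),$$
and its real part is at most $-J(x)-|\xi|^2/4$. Therefore
$$[1](x)=e^{-J(x)}\big(\det(2\pi\nabla^2Q(a))^{-1/2}+O(1/R)\big).$$
For large $R$, it follows that
$$[1](x)\asymp e^{-J(x)},\qquad|[\Phi](x)|\le C(1+|x|)\,[1](x)\qquad(|x|\le R_1/2).\tag{3.4}$$

For $|x|\ge R_1/4$, take $a=R_1x/(4|x|)$ in (3.3). This gives $|[\Phi](x)|\le Ce^{-cR^2}$. Integration by parts gives $|[\Phi](x)|\le CR^C|x|^{-2d-2}$. Taking the geometric mean of these bounds,
$$\int_{|x|\ge R_1/4}|[\Phi](x)|\,dx\le Ce^{-cR^2}.\tag{3.5}$$

Let $\vartheta\colon\mathbb R^d\to[0,1]$ be smooth, equal to $1$ for $|x|\le R_1/4$ and positive exactly for $|x|<R_1/2$, with $|\nabla\vartheta|\le C$. Let $U$ have density proportional to $\vartheta^2[1]$. By (3.5), this density is within $Ce^{-cR^2}$ of $[1]$ in $L^1$, which proves (a). The bound on the density follows from (3.4).

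Put $\Gamma(z)=\int_0^1\nabla^2Q(tz)\,dt-I$. Then $\Gamma$ is symmetric, $|\Gamma(z)|\le C|z|/R$, and $\nabla Q(z)=(I+\Gamma(z))z$. Define $A=[\Gamma]/[1]$ entrywise. The two bounds on $A$ follow from (3.4), (3.5) and $\int[\Gamma]=\Gamma(0)=0$.

Finally, integration by parts in $\xi$ gives
$$x\,[1](x)=[\nabla Q](x)+O(e^{-2R_1^2})=-\operatorname{div}\big((I+A)[1]\big)(x)+O(e^{-2R_1^2})$$
for $|x|<R_1/2$, where the error comes from $\nabla\psi$. Take the scalar product with $\vartheta^2\nabla G$ and integrate. We obtain (b) with
$$b=2(I+A)\nabla\vartheta/\vartheta+O(e^{-2R_1^2})/[1].$$
The bound on $\mathbb E|b(U)|^2$ follows from (3.4) and (3.5), since $\nabla\vartheta=0$ for $|x|\le R_1/4$. ∎

### 3.2 Transport to Gaussian vectors

We use the superposition principle [AGS, Theorem 8.2.1] in the following form. Let $\mu_t$ be a weakly continuous curve of probability measures on a Euclidean space. Suppose that $\partial_t\mu_t+\operatorname{div}(u_t\mu_t)=0$ and $\iint|u_t|^2\,d\mu_t\,dt<\infty$. Then there is a random absolutely continuous path $\gamma_t$, with law $\mu_t$ at each time, such that $\dot\gamma_t=u_t(\gamma_t)$ for almost every $t$.

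**Lemma 3.2.** *Independent copies $U_1,\dots,U_m$ of $U$ can be coupled with independent standard Gaussian vectors $Z_1,\dots,Z_m$ so that*
$$\mathbb P\Big(\max_{k\le m}\Big|\sum_{j\le k}(U_j-Z_j)\Big|>2R\Big)\le Cme^{-cR^2}.$$

*Proof.* We may assume that $m=2^J$. We may also assume that $m\le e^{c_1R^2}$ for a small fixed $c_1$, since otherwise the bound is trivial. Give $(\mathbb R^d)^m$ the norm $\|x\|=\max_k|x_1+\dots+x_k|$.

Start with $\mathbf U=(U_j)$ and $\mathbf Z=(Z_j)$ independent, and set $\mathbf U^t=\mathbf U\cos t+\mathbf Z\sin t$ for $t\in[0,\pi/2]$. Write $A_j=A(U_j)$ and $b_j=b(U_j)$. Let $G$ be smooth and compactly supported, and evaluate its derivatives at $\mathbf U^t$. Lemma 3.1(b) and Gaussian integration by parts give
$$\frac d{dt}\mathbb EG(\mathbf U^t)=-\sin t\cos t\sum_j\mathbb E[A_j:\nabla_j^2G]-\sin t\sum_j\mathbb E[b_j\cdot\nabla_jG].\tag{3.6}$$

Let $I_*=\{1,\dots,m\}$. For a dyadic interval $I\subset I_*$ with $|I|\ge2$, let $\epsilon_{I,j}$ equal $1$ on the left half of $I$ and $-1$ on the right half. Define
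$$D_I=\frac1{|I|}\sum_{j\in I}\nabla_j,\qquad D'_I=\frac1{|I|}\sum_{j\in I}\epsilon_{I,j}\nabla_j,\qquad A_I^+=\sum_{j\in I}A_j,\qquad A_I^-=\sum_{j\in I}\epsilon_{I,j}A_j.$$
Define $Z_I^\pm$ in the same way as $A_I^\pm$. The average of the gradients over the half of $I$ containing $j$ is $D_I+\epsilon_{I,j}D'_I$. Telescoping from $I_*$ down to $\{j\}$, and using the symmetry of $A_j$, we find
$$\sum_jA_j:\nabla_j^2=A_{I_*}^+:D_{I_*}\otimes D_{I_*}+\sum_I\big(2A_I^-:D_I\otimes D'_I+A_I^+:D'_I\otimes D'_I\big).$$
In each term, integrate the first derivative by parts with respect to $\mathbf Z$. This gives $\sin t\sum_j\mathbb E[A_j:\nabla_j^2G]=\mathbb E[H\cdot\nabla G]$, where
$$H_j=\frac{A_{I_*}^+Z_{I_*}^+}{m^2}+\sum_{I\ni j}\frac{\epsilon_{I,j}}{|I|^2}\big(2A_I^-Z_I^++A_I^+Z_I^-\big).$$
By (3.6), the laws of $\mathbf U^t$ solve the continuity equation with the square integrable velocity
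$$u_t(\mathbf U^t)=-\mathbb E[H\cos t+(b_j)_j\sin t\mid\mathbf U^t].$$

Let $\gamma_t$ be the corresponding random path. Its endpoints couple $\mathbf U$ with $\mathbf Z$, and
$$\|\gamma_{\pi/2}-\gamma_0\|\le\tfrac\pi2R+\int_0^{\pi/2}\big(\|u_t(\gamma_t)\|-R\big)_+\,dt.$$
By Markov's and Jensen's inequalities,
$$\mathbb P(\|\gamma_{\pi/2}-\gamma_0\|>2R)\ll\mathbb E(\|H\|-R)_++m\,\mathbb E|b(U)|.\tag{3.7}$$

It remains to estimate $H$. Fix $k$, and let $\{k\}=I_0\subset\dots\subset I_J=I_*$ be the dyadic intervals containing it. The sum of $\epsilon_{I,j}$ over $j\in I$ with $j\le k$ vanishes unless $I$ is one of these intervals, and it never exceeds $|I|/2$.

Let $K_0=I_0$ and $K_i=I_i\setminus I_{i-1}$, and put
$$\alpha_i=R|K_i|^{-1/2}\Big|\sum_{j\in K_i}A_j\Big|,\qquad\beta_i=|K_i|^{-1/2}\Big|\sum_{j\in K_i}Z_j\Big|.$$
Then $R|I_i|^{-1/2}|A_{I_i}^\pm|\le\sum_{l\le i}2^{(l-i)/2}\alpha_l$, and similarly for $Z_{I_i}^\pm$. The Cauchy–Schwarz and Young inequalities give
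$$R\Big|\sum_{j\le k}H_j\Big|\le C\sum_{i=0}^J(\alpha_i^2+\beta_i^2).$$

The variables $\alpha_i,\beta_i$ are independent. By Lemma 3.1, the matrices $RA_j$ are uniformly sub-Gaussian, and $R\sqrt m\,|\mathbb EA_j|\le1$ if $c_1$ is small and $R$ is large. Hence $\mathbb Ee^{c\alpha_i^2}\le2$ and $\mathbb Ee^{c\beta_i^2}\le2$. Summing over $k$, we obtain $\mathbb Ee^{cR\|H\|}\le m4^{J+1}=4m^3$. Thus the right side of (3.7) is $O(m^3e^{-cR^2})$. This is $O(e^{-cR^2/2})$ when $c_1$ is small. ∎

## 4 Rates for the Gibbs–Markov shift

### 4.1 Transfer operators

For functions on $\Omega$, we write $\mathbb Eg=\int g\,d\bar\mu$, $\tilde g=g-\mathbb Eg$ and $S_ng=\sum_{j<n}g\circ\sigma^j$.

We have $P^nu(\omega)=\sum_\alpha\zeta_n(\alpha\omega)u(\alpha\omega)$, where $\alpha$ runs over words of length $n$ and $\zeta_n=\prod_{j<n}\zeta\circ\sigma^j$. Write $[\alpha]$ for the cylinder of $\alpha$. Condition (H1) gives
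$$\zeta_n(\alpha\omega)\asymp\bar\mu[\alpha],\qquad|\zeta_n(\alpha\omega)-\zeta_n(\alpha\omega')|\le C\bar\mu[\alpha]\theta^{s(\omega,\omega')}.\tag{4.1}$$
Let $\|\cdot\|_{\rm Lip}$ be the sum of the supremum norm and the Lipschitz constant for the metric $\theta^s$. By [AD, Theorem 1.6], there is $\kappa<1$ with
$$\|P^nu-\mathbb Eu\|_{\rm Lip}\le C\kappa^n\|u\|_{\rm Lip}.\tag{4.2}$$
Combining these estimates, if $u$ depends only on the first $k$ letters, then
$$\|P^{k+n}u-\mathbb Eu\|_{\rm Lip}\le C\kappa^n\,\mathbb E|u|.\tag{4.3}$$

**Definition 4.1.** Let $h\colon\mathcal A\to[0,\infty)$, viewed also as a function of $a_0$. A function $g\colon\Omega\to\mathbb R^d$ is *dominated by $h$* if $g=\sum_{k\ge0}g_k$, where $g_k$ depends only on $a_0,\dots,a_{2k}$ and $|g_k|\le\theta^{3k}h(a_k)$.

With $w=1+\sum_k\theta^kh(a_k)$, such a function satisfies
$$|g|\le w,\qquad|g(\omega)-g(\omega')|\le\theta^{s(\omega,\omega')}\big(w(\omega)+w(\omega')\big).\tag{4.4}$$

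**Proposition 4.2.** *Let $g$ be dominated by $h\in L^2$. Then $\Sigma_g=\lim_n n^{-1}\operatorname{Cov}(S_ng)$ exists and $\|\Sigma_g\|\le C|h|_2^2$. If $e$ is a unit vector with $\Sigma_ge=0$, then $|e\cdot S_n\tilde g|\ll w+w\circ\sigma^n$ almost everywhere.*

*Proof.* By (4.3), the covariance of $g_k$ and $g_l\circ\sigma^n$ is $O(\theta^{3(k+l)}\kappa^{(n-2k-1)_+}|h|_2^2)$. Summing proves the first assertion.

Next let $\chi=\sum_{n\ge1}P^n\tilde g$. For $n\le k$, we have $|P^n\tilde g_k|\le\theta^{3k}(h(a_{k-n})+\mathbb Eh)$. For $n>k$, (4.1) and (4.3) give $|P^n\tilde g_k|\ll\theta^{3k}\kappa^{(n-2k-1)_+}\mathbb Eh$. Hence $|\chi|\ll w$.

The function $m=\tilde g-\chi\circ\sigma+\chi$ lies in $L^2$ and satisfies $Pm=0$, so $\Sigma_g=\mathbb E[mm^T]$. If $\Sigma_ge=0$, then $e\cdot m=0$, and the sum telescopes. ∎

For $z\in\mathbb C^d$, define $P_zu=P(e^{z\cdot\tilde g}u)$. We will apply the next result to truncated observables, so its uniformity in $h$ and $\rho$ matters.

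**Proposition 4.3.** *Let $g$ be dominated by a bounded function $h$. Suppose that $\rho\in(0,1]$ and $\mathbb E[(1+h)^2e^{\rho h}]\le K$. Then there is a holomorphic function $\Lambda$ on $|z|<c\rho$, real on real arguments, with*
$$|\Lambda(z)|\le C|z|^2,\qquad\nabla^2\Lambda(0)=\Sigma_g.$$
*For these $z$ there are functions $\phi_z$ with $\mathbb E|\phi_z|\le C$ and*
$$\mathbb E\big|P_z^n1-e^{n\Lambda(z)}\phi_z\big|\le Ce^{-cn}\qquad(n\ge0).\tag{4.5}$$
*The constants depend only on $K$, $d$ and the shift.*

*Proof.* Put $\beta_0=(1-\theta)\rho/2$. Jensen's inequality and the invariance of $\bar\mu$ give
$$\mathbb E[w^2e^{2\beta_0w}]\le C.\tag{4.6}$$
For $j\in\{0,1\}$ and $0\le\beta\le2\beta_0$, let $\Xi(t)=t^je^{\beta t}$. Define $\|u\|_{j,\beta}$ as the least $B$ such that
$$|u(\omega)|\le B\,\Xi(w(\omega)),\qquad|u(\omega)-u(\omega')|\le B\,\theta^{s(\omega,\omega')}\,\Xi\big(\max\{w(\omega),w(\omega')\}\big).$$
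Since $h$ is bounded, each of these norms is equivalent to $\|\cdot\|_{\rm Lip}$, though not uniformly in $h$.

For a word $\alpha$ of length $n$, put $w_\alpha=1+\sum_{k<n}\theta^kh(\alpha_k)$. Then $w_\alpha\le w(\alpha\omega)\le w_\alpha+\theta^nw(\omega)$. So $\sum_\alpha\bar\mu[\alpha]\Xi(w_\alpha)\le C$ by (4.6), and (4.1) yields
$$\|P^nu\|_{j,\theta^n\beta}\le C\|u\|_{j,\beta}.\tag{4.7}$$

Let $u_n$ be the conditional expectation of $u$ given the first $n$ letters. By (4.1) and (4.6), the function $\omega\mapsto(u-u_n)(\alpha\omega)$ has norm at most $C\theta^n\Xi(w_\alpha)\|u\|_{j,\beta}$. Hence $\|P^n(u-u_n)\|_{j,\beta}\le C\theta^n\|u\|_{j,\beta}$. Apply $P^n$ once more, using (4.7) for this term and (4.3) for $u_n$. We obtain
$$\|P^nu-\mathbb Eu\|_{j,\beta}\le Ce^{-cn}\|u\|_{j,\beta}\qquad(n\ge0).\tag{4.8}$$

By (4.4), we have $\|e^{z\cdot\tilde g}-1\|_{1,C_1|z|}\le C|z|$ for some constant $C_1$. Restrict $z$ so that $C_1|z|\le(1-\theta)\beta_0/2$, and let $\beta_1=(1+\theta)\beta_0/2$. Weights multiply when functions are multiplied, so (4.7) with $n=1$ gives
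$$\|(P_z-P)u\|_{1,\beta_1}\le C|z|\,\|u\|_{0,\beta_0}.\tag{4.9}$$
Since $te^{\beta_1t}\le C\rho^{-1}e^{\beta_0t}$, the operator $P_z-P$ has norm at most $C|z|/\rho$ for $\|\cdot\|_{0,\beta_0}$.

The family $P_z$ is holomorphic. By (4.8), the resolvent of $P$ is uniformly bounded on a small circle around $1$ and on a circle enclosing the rest of the spectrum. For $|z|<c\rho$, standard perturbation theory therefore gives a simple eigenvalue $\lambda(z)=e^{\Lambda(z)}$ near $1$, together with (4.5). Here $\phi_z$ is the spectral projection of the constant function $1$. The eigenfunction $u_z=\phi_z/\mathbb E\phi_z$ satisfies $\|u_z\|_{0,\beta_0}\le C$.

Integrating $P_zu_z=\lambda(z)u_z$ gives
$$\lambda(z)-1=\mathbb E[(e^{z\cdot\tilde g}-1)u_z]=O(|z|).$$
Also,
$$(I-P)(u_z-1)=(P_z-P)u_z-(\lambda(z)-1)u_z.$$
By (4.8) and (4.9), it follows that $\|u_z-1\|_{1,\beta_0}\le C|z|$. Using (4.6) and $\mathbb E\tilde g=0$,
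$$\lambda(z)-1=\mathbb E[e^{z\cdot\tilde g}-1-z\cdot\tilde g]+\mathbb E[(e^{z\cdot\tilde g}-1)(u_z-1)]=O(|z|^2).$$
Finally, $n^{-1}\log\mathbb Ee^{z\cdot S_n\tilde g}\to\Lambda(z)$ uniformly near $0$. Thus $\Lambda$ is real on real arguments and $\nabla^2\Lambda(0)=\Sigma_g$. ∎

### 4.2 Approximation via independent sums

Call a probability measure $\nu$ on $\Omega$ *$K$-regular* if $\nu\le K\bar\mu$ and $\|\sigma^k_*\nu-\bar\mu\|_{\rm TV}\le Ke^{-k/K}$ for all $k\ge0$.

**Theorem 4.4.** *Assume the hypotheses of Proposition 4.3 and that $\Sigma_g\ge K^{-1}I$. Let $\omega$ have a $K$-regular law. For all $n,\ell\ge1$, there is a coupling of $\omega$ with a Brownian motion $B$ of covariance $\Sigma_g$ such that*
$$\mathbb P\Big(\max_{k\le n}|S_k\tilde g(\omega)-B(k)|>C\ell/\rho\Big)\le Cne^{-c\ell}.$$
*The constants depend only on $K$, $d$ and the shift.*

*Proof.* We may assume that $\ell$ is large. Set
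$$L=\lceil\ell/\rho^2\rceil,\qquad D=(L\Sigma_g)^{-1/2},\qquad\mathcal S_k=D\,S_k\tilde g,\qquad Q(z)=L\Lambda(Dz).$$
Both $\|D\|$ and $\|D^{-1}\|^{-1}$ have order $\rho/\sqrt\ell$. By Proposition 4.3 and Cauchy's estimates, $Q$ satisfies (3.1) with $R=c\sqrt\ell$. Let $U$ be given by Lemma 3.1.

For real $z$ of norm $c\rho/2$ and $k\le2L$, (4.5) gives $\mathbb Ee^{z\cdot S_k\tilde g}\le Ce^{C\ell}$. Chernoff's bound, applied to each coordinate, yields
$$\bar\mu(|\mathcal S_k|>C\sqrt\ell)\le Ce^{-\ell}\qquad(k\le2L).\tag{4.10}$$

*Step 1: one block.* Let $\omega'\sim\bar\mu$ and let $Z$ be an independent standard Gaussian vector. Denote by $\pi$ the law of $(\sigma^L\omega',Z+\mathcal S_L(\omega'))$. Its first marginal is $\bar\mu$. We claim that if $(\eta,u)\sim\pi$ and $U$ is independent of $(\eta,u)$, then the laws of
$$(\sigma^L\eta,\,u+\mathcal S_L(\eta))\qquad\text{and}\qquad(\eta,\,u+U)\tag{4.11}$$
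are within $Ce^{-c\ell}$ in total variation.

Both laws have densities with respect to $\bar\mu\times{\rm Lebesgue}$. With $z=iD\xi$, their Fourier transforms in the second variable are
$$e^{-|\xi|^2/2}P_z^{2L}1\qquad\text{and}\qquad e^{-|\xi|^2/2}\,\mathbb E[e^{i\xi\cdot U}]\,P_z^L1.$$
For $|\xi|\le\delta R$, use (4.5), Lemma 3.1(a), the identity $e^{L\Lambda(z)}=e^{Q(i\xi)}$ and $L\ge\ell$. They show that the difference has $L^1(\bar\mu)$ norm at most $Ce^{-c\ell}e^{-|\xi|^2/2}$. For the remaining $\xi$, this norm is at most $2e^{-|\xi|^2/2}$.

By Fourier inversion, the densities differ by $O(e^{-c\ell})$ in $L^1(\bar\mu)$, uniformly in the second variable. Integrate this bound over a ball of radius $C\sqrt\ell$. By (4.10) and $|U|\le R$, both laws give mass $O(e^{-c\ell})$ to the complement of that ball. The claim follows.

*Step 2: iteration.* By (4.11), we can couple $(\eta,u)\sim\pi$ with $(\eta',u',U')\sim\pi\otimes{\rm law}(U)$ so that
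$$\eta'=\sigma^L\eta,\qquad u+\mathcal S_L(\eta)=u'+U',$$
except with probability $Ce^{-c\ell}$. Regard the conditional law of $(\eta',u',U')$ given $(\eta,u)$ as a Markov kernel.

Start from $(\eta_1,u_1)\sim\pi$ and apply the kernel repeatedly, producing $(\eta_j,u_j,U_j)$ for $j\ge2$. By induction, $(\eta_j,u_j)$ has law $\pi$ and is independent of $U_2,\dots,U_j$, which are independent copies of $U$. Add one more independent copy $U_1$. By regularity, we can also arrange that $\eta_1=\sigma^L\omega$, except with probability $Ce^{-c\ell}$.

Let $m=\lceil n/L\rceil$. Outside an event of probability $Cme^{-c\ell}$, we have
$$\mathcal S_{jL}(\omega)-\sum_{i\le j}U_i=\mathcal S_L(\omega)-U_1+u_j-u_1\qquad(1\le j\le m).$$
By (4.10), each term on the right is at most $C\sqrt\ell$, outside another event of probability $Cme^{-c\ell}$.

*Step 3: Brownian motion.* Couple the $U_i$ with Gaussian vectors $Z_i$ by Lemma 3.2. Put $B(jL)=D^{-1}\sum_{i\le j}Z_i$, and interpolate with independent Brownian bridges. Since $\|D^{-1}\|\sqrt\ell\ll\ell/\rho$, the required estimate holds at multiples of $L$.

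For any other $k\le n$, consider the increments of both processes since the preceding multiple of $L$. By (4.10) and a Gaussian tail bound, they exceed $C\ell/\rho$ with probability at most $Ce^{-\ell}$. A union bound completes the proof. ∎

### 4.3 Unbounded observables

Call a pair $(n,x)$ *$K$-admissible* if $n\ge2$, $x\ge\log n$ and
$$\int_{\{\tau\le x\}}\tau^2\exp\Big(\frac{\tau\log n}{Kx}\Big)\,d\mu\le K.$$
For a suitable fixed $K\ge1$ and all large $n$, this holds in the following two cases.

* The tails are as in Theorem 2.1 and $x\ge(\log n)^{1/\gamma}$. On $\{\tau\le x\}$, the exponent is at most $\tau^\gamma/K$.
* The tails are as in Theorem 2.2 and $x\ge n^{1/p}$. Since $(\log t)/t$ decreases for $t\ge e$, the exponent is at most $C+(p/K)\log\tau$ on $\{\tau\le x\}$.

Define
$$\varepsilon(n,x)=\frac n{x^2}\int_{\{\tau>x\}}\tau^2\,d\mu,\qquad\mathcal E_{n,x}(\omega)=\sum_{j\ge0}\theta^{(j-n)_+}\tau(a_j)1_{\{\tau(a_j)>x\}}.$$
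From now on, $w=1+\sum_k\theta^k\tau(a_k)$. For admissible pairs we have
$$\max_{k\le n}w\circ\sigma^k\ll x+\mathcal E_{n,x},\qquad\bar\mu(\mathcal E_{n,x}>x)\ll\varepsilon(n,x),\tag{4.12}$$
where the second bound is Markov's inequality.

**Proposition 4.5.** *Let $g$ have mean zero and be dominated by $C_g\tau$, where $C_g\ge1$. Given $A,K\ge1$, there is $C>0$ with the following property. If $(n,x)$ is $K$-admissible and $\omega$ has a $K$-regular law, then $\omega$ can be coupled with a Brownian motion $B$ of covariance $\Sigma_g$ so that, outside an event of probability $Cn^{-A}$,*
$$\max_{k\le n}|S_kg-B(k)|\le C\big(x+\mathcal E_{n,x}+x\varepsilon+x\sqrt\varepsilon\,\xi\big).$$
*Here $\varepsilon=\varepsilon(n,x)$, and $\xi$ has the law of the supremum norm on $[0,1]$ of a standard Brownian motion. In particular,*
$$\mathbb P\Big(\max_{k\le n}|S_kg-B(k)|>Cx\Big)\le C(\varepsilon+n^{-A}).\tag{4.13}$$

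*Proof.* We may assume that $n$ is large. Proposition 4.2 and (4.12) control the component of $S_kg$ in $\ker\Sigma_g$. After projecting onto the range of $\Sigma_g$, we may therefore assume that $\Sigma_g$ is positive definite.

Let $g'=\sum_kg_k1_{\{\tau(a_k)\le x\}}$ and $g''=g-g'$. Then
$$\max_{k\le n}|S_kg''|\ll\mathcal E_{n,x},\qquad n|\mathbb Eg'|=n|\mathbb Eg''|\ll x\varepsilon.$$
For each vector $e$, the map $g\mapsto(e\cdot\Sigma_ge)^{1/2}$ is a seminorm. Proposition 4.2 applied to $g''$ thus gives
$$\|\Sigma_g-\Sigma_{g'}\|\ll|\tau1_{\{\tau>x\}}|_2=x\sqrt{\varepsilon/n}.$$
The right side tends to zero as $n\to\infty$, because $x\ge\log n$. So $\Sigma_{g'}$ is uniformly positive definite, and $\|\Sigma_g^{1/2}-\Sigma_{g'}^{1/2}\|$ obeys the same bound.

Apply Theorem 4.4 to $g'$, with $h=C_g\tau1_{\{\tau\le x\}}$, with $\rho=(\log n)/(C_gKx)$, and with $\ell$ a large multiple of $\log n$. This approximates $S_k\tilde g'$ by $\Sigma_{g'}^{1/2}B_0(k)$, where $B_0$ is standard, with error $O(x)$ outside an event of probability $Cn^{-A}$. Taking $B=\Sigma_g^{1/2}B_0$ proves the first assertion.

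For (4.13), we may assume that $\varepsilon\le1$. Then use (4.12) and $\mathbb P(\sqrt\varepsilon\,\xi>1)\ll\varepsilon$. ∎

## 5 Rates for maps and flows

### 5.1 Reduction to an observable on the shift

Consider the mean zero function $f=(V,\varphi-\bar\varphi)\colon Y\to\mathbb R^{N+1}$. We have $V=\sum_{j<\tau}v_X\circ T^j$, where $v_X=\int_0^rv\circ\Psi_s\,ds$. Both $v_X$ and $r$ are bounded, and are uniformly Hölder on the sets $T^jY_a$. Increasing $\theta$ preserves (H1). After doing so, (H2) gives
$$|f|\ll\tau,\qquad|f(F^ky)-f(F^ky')|\ll\theta^{3k}\tau(F^ky)\quad\text{if }s(y,y')>2k.\tag{5.1}$$
We identify functions on $\Omega$ with their lifts to $Y$.

**Lemma 5.1.** *We have $f=g+\chi\circ F-\chi$ almost everywhere, where $g$ is a mean zero function on $\Omega$ dominated by a multiple of $\tau$, and $|\chi|\ll w$. Moreover, if $y$ has law $\bar\varphi^{-1}\varphi\,d\mu$, then the law $\nu$ of $\omega(Fy)$ is $K$-regular for some $K$.*

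*Proof.* For each word $\alpha$ of length $2k+1$, choose $y_\alpha\in Y$ whose itinerary begins with $\alpha$. Put $f_k=f(F^ky_\alpha)$ on $[\alpha]$. By (5.1),
$$|f_k-f\circ F^k|\ll\theta^{3k}\tau(a_k).$$
Let $g_0=f_0$ and $g_k=f_k-f_{k-1}\circ\sigma$ for $k\ge1$. Define $g=\sum_kg_k$ and $\chi=\sum_k(f_k-f\circ F^k)$. These have the stated bounds, and telescoping gives $g=f+\chi-\chi\circ F$.

Since $\varphi\ll\tau$, the density of $\nu$ is at most a multiple of $P\tau$, which is bounded by (4.1). For a function $G$ on $\Omega$ with $|G|\le1$, invariance gives
$$\bar\varphi\int G\,d\sigma^j_*\nu=\int(\varphi\circ F^k)\,(G\circ\sigma^{j+k+1})\,d\mu.$$
The last coordinate of $f_k$ approximates $\varphi\circ F^k-\bar\varphi$ in $L^1$ to within $C\theta^{3k}$. Substitute it, take $k=\lfloor j/2\rfloor$, and apply (4.3). The right side becomes $\bar\varphi\,\mathbb EG+O(e^{-cj})$. ∎

### 5.2 Passage to real time

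Let $\hat S(t)=\int_0^tv(\Psi_sFy)\,ds$ be the process started at the next return to $Y$. Both $S$ and $\hat S$ are Lipschitz with constant $|v|_\infty$, so
$$|S(t)-\hat S(t)|\le2|v|_\infty\min\{\varphi(y),t\}.\tag{5.2}$$

Suppose that $Fy$ is coupled with a Brownian motion $B=(B^1,B^2)$ in $\mathbb R^N\times\mathbb R$ of covariance $\Sigma_g$. Put
$$\Theta(s)=\bar\varphi s+B^2(s),\qquad\mathcal L(t)=\inf\{s\ge0:\Theta(s)=t\},$$
$$D_m=\max_{k\le m}\Big|\sum_{j=1}^kf(F^jy)-B(k)\Big|.$$
Let $O_m$ be the largest oscillation of $(B^1,\Theta)$ over an interval $[k,k+1]$ with $k\le m$. If $\mathcal L(t)\le m$, then
$$|\hat S(t)-B^1(\mathcal L(t))|\le(1+|v|_\infty)(D_m+O_m).\tag{5.3}$$
Indeed, let $k=\lfloor\mathcal L(t)\rfloor$ and $t_k=\sum_{j=1}^k\varphi(F^jy)$. Then $|t_k-t|\le D_m+O_m$. Also $\hat S(t_k)=\sum_{j=1}^kV(F^jy)$ is within $D_m+O_m$ of $B^1(\mathcal L(t))$. The Lipschitz property gives (5.3).

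By the strong Markov property, $j\mapsto B^1(\mathcal L(j))$ is a random walk. The stopping time $\mathcal L(1)$ has exponential tails, and hence so do the steps. By Wald's identities, the steps have mean zero and covariance
$$\Sigma=\bar\varphi^{-1}\operatorname{Cov}B^1(1).$$

We use Zaitsev's theorem [Z1], as stated in [Z2, Corollaries 1 and 2]. A centred random walk in $\mathbb R^N$ whose steps have an exponential moment can be coupled with a Brownian motion of the same covariance in either of the following ways. For singular covariance, apply the theorem in the span of the steps.

1. For a given $n\ge2$, the maximal error at integer times up to $n$ exceeds $C\log n+t$ with probability at most $e^{-ct}$, for all $t\ge0$.
2. The error at time $j$ is almost surely $O(\log j)$.

In this section and the next, $W$ also denotes a Brownian motion on $[0,\infty)$ with covariance $\Sigma$. Write
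$$\Delta_n=\sup_{t\le n}|S(t)-W(t)|.$$
By Brownian scaling, $n^{-1/2}\Delta_n$ is the uniform distance in a coupling of $W_n$ and $W$.

**Proposition 5.2.** *Let $A,K\ge1$, let $(2n,x)$ be $K$-admissible, and put $\varepsilon=\varepsilon(2n,x)$. There is a coupling such that, outside an event of probability $Cn^{-A}$,*
$$\Delta_n\le C\big(x+\min\{\tau(y),n\}+\min\{\mathcal E,n\}+x\varepsilon+x\sqrt\varepsilon\,\xi\big),\tag{5.4}$$
*where $\mathcal E=\mathcal E_{2n,x}(\omega(Fy))$ and $\xi$ is as in Proposition 4.5. In particular,*
$$\mathbb P(\Delta_n>Cx)\le C(\varepsilon+n^{-A}).\tag{5.5}$$
*The constant $C$ does not depend on $n$ or $x$.*

*Proof.* Apply Proposition 4.5 to $g$ and $\omega(Fy)$, with horizon $2n$. By Lemma 5.1 and (4.12), its bound also holds for $D_{2n}$. Couple the walk $B^1(\mathcal L(j))$ with $W$ by the first form of Zaitsev's theorem.

Outside an event of probability $Cn^{-A}$, Gaussian tail bounds and $\bar\varphi\ge1$ give the following:

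* $\mathcal L(n)\le2n$ and $\sup_{t\le n}|W(t)|\le n$;
* $O_{2n}$ and the oscillations of $W$ on unit intervals in $[0,n]$ are $O(\log n)$.

Use (5.3) at integer times, then (5.2) and the Lipschitz property. This proves (5.4) with $\mathcal E$ in place of $\min\{\mathcal E,n\}$. Off the exceptional event we also have $\Delta_n\ll n$, so the minimum may be inserted.

For (5.5), argue as for (4.13). The only new term is $\min\{\tau(y),n\}$. It can exceed $x$ only if $x<n$, and then this has probability at most $C\int_{\{\tau>x\}}\tau\,d\mu\ll\varepsilon$. ∎

Under every coupling, $(\mathbb E\Delta_n^{2q})^{1/2}\ll n^q$. By Cauchy–Schwarz, an event of probability $Cn^{-2q}$ therefore contributes $O(1)$ to $\mathbb E\Delta_n^q$. We take $A=2q$ in the next subsection.

### 5.3 Proofs of Theorems 2.1 and 2.2

*Proof of Theorem 2.1.* Take $x=K_1(\log 2n)^{1/\gamma}$, with $K_1$ so large that $\varepsilon(2n,x)\ll n^{-A}$. By (5.5), $\mathbb P(\Delta_n>Cx)\ll n^{-A}$. This gives the Prokhorov bound, and also $\mathbb E\Delta_n^q\ll x^q$. ∎

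*Proof of Theorem 2.2.* Here $\varepsilon(2n,x)\ll nx^{-p}$. For $x=(2n)^{3/(2(p+1))}$, both $nx^{-p}$ and $x/\sqrt n$ have order $n^{-(p-2)/(2(p+1))}$. So (5.5) gives the Prokhorov bound.

For the Wasserstein bounds, take $x=(2n)^{1/p}$, so that $\varepsilon\ll1$. Let $m_q$ equal $n^{q/p}$, $n\log n$ or $n^{q+1-p}$, according as $q<p$, $q=p$ or $q>p$. If $\tau\in L^p$, take $m_p=n$ instead. We must show that $\mathbb E\Delta_n^q\ll m_q$.

Put $\tau_*=\min\{\tau,n\}1_{\{\tau>x\}}$. Integrating the tail bound gives, in every case,
$$x^q+n^{(q+1-p)_+}\ll m_q,\qquad n\int\tau_*\,d\mu\ll x,\qquad n\int\tau_*^q\,d\mu\ll m_q.$$
It remains to estimate the two minima in (5.4). For the first,
$$\mathbb E\min\{\tau(y),n\}^q\ll x^q+n\int\tau_*^q\,d\mu+n^q\int_{\{\tau>n\}}\tau\,d\mu\ll m_q.$$
For the second, we may work under $\bar\mu$, since $\nu\le K\bar\mu$. We have
$$\min\{\mathcal E,n\}\le\sum_{j\le2n}\tau_*(a_j)+\sum_{i\ge1}\min\{\theta^i\tau(a_{2n+i}),n\}.$$

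By (4.1), conditionally on all later letters, $\tau_*(a_j)$ exceeds $t$ with probability at most $\min\{1,C\mu(\tau_*>t)\}$. The terms of the first sum are thus dominated by independent variables with this tail. Rosenthal's inequality for nonnegative independent variables [R] bounds the $q$-th moment of that sum by
$$C\Big(n\int\tau_*\,d\mu\Big)^q+Cn\int\tau_*^q\,d\mu\ll m_q.$$

Let $p'=\min\{q,p-1\}$. The $i$-th term of the second sum has $q$-th moment at most $\theta^{ip'}n^{q-p'}\int\tau^{p'}d\mu$. By Minkowski's inequality, that sum has $q$-th moment $O(n^{(q+1-p)_+})$. Hence $\mathbb E\Delta_n^q\ll m_q$. ∎

### 5.4 Proof of Theorem 2.3

Let $n_0=0$ and $n_k=2^{2^k}$ for $k\ge1$. Put $x_k=K_1(\log n_{k+1})^{1/\gamma}$, with $K_1$ so large that $\varepsilon(n_{k+1},x_k)\ll1/n_{k+1}$. We construct $\omega\sim\bar\mu$ and a Brownian motion $B$ inductively.

Suppose that the first $n_k$ letters, forming a word $\alpha$, and the path of $B$ on $[0,n_k]$ have been chosen. Under $\bar\mu$, the conditional law of the remaining letters has density $\zeta_{n_k}(\alpha\,\cdot)/\bar\mu[\alpha]$. By (4.1) and (4.2), it is $K$-regular for a fixed $K$.

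Apply Proposition 4.5 to this law, with parameters $(n_{k+1},x_k)$ and $A=1$. Sample the resulting pair $(\omega^{(k)},B^{(k)})$ conditionally independently of the past, given $\alpha$. Append the first $n_{k+1}-n_k$ letters of $\omega^{(k)}$ to $\alpha$, and extend $B$ to $[n_k,n_{k+1}]$ using the increments of $B^{(k)}$. The completed sequence $\omega$ has law $\bar\mu$. The process $B$ is a Brownian motion, because each $B^{(k)}$ is one conditionally on the past.

The sequences $\omega^{(k)}$ and $\sigma^{n_k}\omega$ both have law $\bar\mu$ and share their first $n_{k+1}-n_k$ letters. By (4.4) and (4.12), their Birkhoff sums up to that time differ by $O(x_k)$, except with probability $O(1/n_{k+1})$. Now apply (4.12), (4.13) and the Borel–Cantelli lemma. Almost surely, for $n_k\le j\le n_{k+1}$,
$$|S_jg(\omega)-B(j)|+w(\sigma^j\omega)=O(x_0+\dots+x_k)=O\big((\log j)^{1/\gamma}\big).\tag{5.6}$$

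Since $\|\sigma^j_*\nu-\bar\mu\|_{\rm TV}\to0$, Goldstein's maximal coupling theorem [G] couples $\omega(Fy)$ with $\omega$ so that the two sequences almost surely agree from some index onward. Their Birkhoff sums then differ by an almost surely bounded amount. By Lemma 5.1 and (5.6), $D_m=O((\log m)^{1/\gamma})$.

Almost surely, $O_m=O(\log m)$ and $\mathcal L(t)\le2t$ for large $t$. Combine (5.2) and (5.3) with the second form of Zaitsev's theorem. This proves the result at integer times. It extends to all times because $S$ is Lipschitz and the oscillation of $W$ on $[j,j+1]$ is almost surely $O(\log j)$. ∎

## 6 Lower bounds

Part (a) of Theorem 2.4 uses the classical argument on short increments, due to Bártfai [Ba]. Part (b) uses long excursions, as does the almost sure lower bound in [C1]. All the estimates below hold for every coupling.

*Proof of Theorem 2.4(a).* Let $x=\epsilon\log n$, and consider $\lfloor n/x\rfloor$ disjoint intervals of length $x$ in $[0,n]$. The increments of $W$ on these intervals are independent. Since $\Sigma\ne0$, each has norm greater than $(|v|_\infty+2)x$ with probability at least $e^{-Cx}$. This is at least $n^{-1/2}$ if $\epsilon$ is small.

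With probability tending to one, some increment is that large. The corresponding increment of $S$ has norm at most $|v|_\infty x$. Thus $\mathbb P(\Delta_n\ge x)\to1$, which implies all three assertions. ∎

*Proof of Theorem 2.4(b).* Fix $K>1$ and put $\beta=\mu(x<\tau\le Kx)$. We claim that, for large $x$ with $x\le cn$,
$$\mathbb P(\Delta_n\ge c_0x/4)\ge c\min\{1,n\beta\}-Cne^{-cx}.\tag{6.1}$$

Let $m=\lfloor c_1n\rfloor$ with $c_1$ small. For $1\le j\le m$, define
$$E_j=\Big\{x<\tau(a_j)\le Kx,\quad\sum_{i<j}\tau(a_i)\le2m\int\tau\,d\mu\Big\}.$$
By Markov's inequality and (4.1), we have $\mu(E_j)\asymp\beta$ and $\mu(E_i\cap E_j)\ll\beta^2$ for $i\ne j$. The second moment method gives
$$\mu\Big(\bigcup_jE_j\Big)\ge c\min\{1,n\beta\}.$$
The same bound holds for the law of $y$, since $\varphi\ge1$.

On $E_j$, the excursion starting at $F^jy$ takes place within the time interval $[0,n]$ and lasts at most $|r|_\infty Kx$. It changes $S$ by a vector of norm at least $c_0x$. On the other hand, $W$ changes by $c_0x/2$ over some such interval with probability at most $Cne^{-cx}$. This proves (6.1).

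Suppose that $\mu(\tau>t)\asymp t^{-p}$, and choose $K$ so that $\beta\asymp x^{-p}$. For large $n$, (6.1) gives
$$\mathbb P(\Delta_n\ge c_0x/4)\ge cnx^{-p}\qquad(n^{1/p}\le x\le cn).$$
Taking $x=n^{3/(2(p+1))}$ proves the Prokhorov lower bound. Integrating in $x$ gives
$$\mathbb E\Delta_n^q\ge cn\int_{n^{1/p}}^{cn}x^{q-1-p}\,dx.$$
The right side has order $n^{q/p}$, $n\log n$ or $n^{q+1-p}$, according as $q<p$, $q=p$ or $q>p$. These are the three Wasserstein lower bounds.

Finally, suppose that $-\log\mu(\tau>t)\asymp t^\gamma$ with $\gamma<1$. For large $K$, we have $\beta\ge e^{-Cx^\gamma}$. Take $x=(\epsilon\log n)^{1/\gamma}$ with $\epsilon$ small. Then $n\beta\ge1$ and $ne^{-cx}\to0$. By (6.1), $\Delta_n\ge c_0x/4$ with probability bounded below, which gives the stated order in both metrics. ∎
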